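\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{exple}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\varepsilon}
\def\co{\colon\thinspace}

\begin{document}

\title{Polynomial coordinates on nilpotent groups and algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated nilpotent group $G$, with or without torsion, has elements $g_1,\dots,g_m$ and polynomial maps $P_i$ from $G$ to the integers modulo the order of $g_i$ such that $x=g_1^{P_1(x)}\cdots g_m^{P_m(x)}$ for all $x\in G$. The degree of the $P_i$ is bounded in terms of the nilpotency class alone. Thus Mal'cev's coordinates and Lazard's logarithm have a substitute which is valid at all primes, in all ranks and for all exponents.

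It follows that polynomial maps into $G$ reduce to polynomial maps into cyclic groups, that polynomial sections of extensions of $G$ are detected on cyclic subgroups, and that $G$ becomes polynomially isomorphic to an abelian group after multiplication by an abelian group.

We apply this to pointed algebraic theories having a binary operation with neutral element. Every finite nilpotent model of such a theory is a polynomial retract of an abelian group, again with a degree depending only on its class.
\vspace{.3cm}

\textit{Mathematics Subject Classification:} 20F18; 20D15; 18C10; 08A40
\vspace{.3cm}

\textit{Keywords}: polynomial maps; cross-effects; nilpotent groups; algebraic theories
\end{abstract}

\maketitle

The cross-effects of Eilenberg and Mac Lane \cite{EML}, and the polynomial maps of Passi \cite{Pa} which are their counterpart for functions on a group, turn many non-linear questions into linear ones, provided that the values lie in abelian groups. Hartl and Vespa \cite{HV} carried this out in degree two on an arbitrary pointed algebraic theory. Their work rests on the polynomial quotients $T_nU_E$ of the standard projective functor, which on groups are Passi's functors $I/I^{n+1}$. As further steps they name higher degrees, values in non-abelian groups, and nilpotent categories; for the latter in class two see \cite{GHV}. A basic question underlies these steps: can a nilpotent object $X$ be rebuilt, by polynomial formulas, from one of the abelian groups $T_nU_E(X)$?

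We show that it can, for finitely generated groups and for finite algebras, with $n$ depending only on the class. Our main result (Theorem \ref{main}) states that a finitely generated nilpotent group $G$ of class at most $c$ satisfies an identity
$$x=g_1^{P_1(x)}\,g_2^{P_2(x)}\cdots g_m^{P_m(x)}\qquad(x\in G).$$
Here $g_i\in G$, and $P_i$ is a polynomial map in Passi's sense from $G$ to the integers modulo the order of $g_i$. The degree of $P_i$ is at most a number $d(c)$ which does not depend on the rank of $G$, on the primes occurring in its torsion, or on the exponent of this torsion. We obtain $\log d(c)=O(c^6\log c)$.

For $c=1$ this is the structure theorem for finitely generated abelian groups. Polynomial coordinates are classical in three further situations. Torsion-free groups have the coordinates of Mal'cev and Hall \cite{Hall}. For $p$-groups with $p>c$, Lazard's logarithm \cite{Laz} identifies the group with a Lie ring. For $p$-groups of bounded exponent, Jennings' theory \cite{Jen} gives coordinates whose degree depends on the exponent.

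None of these constructions extends as it stands. Coordinates taken along a polycyclic series involve carries, whose degree is unbounded already for cyclic groups (Example \ref{carry}). An addition defined by words, as in Lazard's theory, need not exist even in class two \cite{KM}. The degree $d(c)$ cannot be taken equal to $c$, by Rips' example \cite{Rips}, and this failure occurs at every prime \cite{BM}. Finally, the $g_i$ must be allowed to be redundant, since all non-trivial subgroups of the quaternion group contain its centre.

The theorem has three main consequences. First, a polynomial map with values in $G$ is a product of polynomial maps with values in cyclic subgroups (Corollary \ref{retract}). So, for maps, the group-valued theory reduces to Passi's at the price of a constant factor in the degree. Secondly, a surjection of nilpotent groups onto $G$ has a polynomial section of bounded degree as soon as it has one over every cyclic subgroup (Theorem \ref{sections}). The kernel need not be central or abelian. This extends the splitting of pure extensions of finitely generated abelian groups. Thirdly, there are abelian groups $A,A'$ and a bijection
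$$G\times A\longrightarrow A'$$
which is polynomial in both directions, with degrees bounded in terms of $c$ (Theorem \ref{stable}). Thus the multiplication of $G\times A$ is a polynomial law of bounded degree on an abelian group, as the Baker--Campbell--Hausdorff law is when $p>c$.

In particular the $P_i$ separate the points of $G$, so that the dimension subgroup $D_{d(c)+1}(G)$ is trivial, a property whose study goes back to Plotkin \cite{Plo}. We do not pursue this by-product. Separation of points is governed by central extensions with kernel $\mathbb Q/\Z$, see \cite[\S3]{HMP}. Our concern is the existence of a polynomial \emph{left inverse}, which an embedding does not provide: see again Example \ref{carry}.

We then pass to the setting of \cite{HV}, assuming that the generator $E$ of the theory has a comultiplication with counit. This covers loops and all pointed Mal'cev varieties. For a finite model $X$ of class at most $c$ and $n=c\,d(c)$, the canonical map
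$$X\longrightarrow T_nU_E(X)$$
has a polynomial left inverse. Moreover, all operations of $X$ are restrictions of polynomial maps of degree at most $n$ on a finite abelian group (Theorem \ref{theories}). Aichinger \cite{Aic} obtained coordinates on nilpotent algebras with bounds depending on the size of the algebra; here the bound depends neither on the size nor on the theory.

The core of the proof is a decomposition theorem for polynomial maps from abelian groups to nilpotent groups (Theorem \ref{decomp}). Cross-effects reduce it to maps of boundedly many variables, all of roughly the same order. The carries of such a map are then removed by means of explicit integer-valued polynomials. The preliminary material on cubes follows ideas of Lazard, Leibman, Host--Kra and Green--Tao--Ziegler \cite{Laz,Lei,HK,GTZ}. We prove what we need of it, so that the only non-elementary input is the Hall--Petresco formula.

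Our coordinates are not natural in $G$, and we do not claim that the bound on $d(c)$ is sharp. We do not know whether the factor $A$ above can always be taken to be trivial.

\tableofcontents

\section{Polynomial maps}

\subsection{Cubes and degree}
An \emph{algebra} is a set with a family of finitary operations; groups are regarded as algebras in the usual way. We write $\gamma_i(G)$ for the lower central series of a group $G$, with $\gamma_0(G)=\gamma_1(G)=G$, and $I(G)$ for the augmentation ideal of $\Z[G]$. The order of $g\in G$ is denoted by $o(g)$, with $o(g)=0$ if it is infinite. Bounds on degrees and on nilpotency classes are integers $\ge1$.

For $\e\in\{0,1\}^n$ and $S\subset\{1,\dots,n\}$ we put $\e_S=\prod_{i\in S}\e_i$. We identify $S$ with the vertex of $\{0,1\}^n$ whose support is $S$.

\begin{defi}\label{defdeg}
For an algebra $Y$, let $C^n_d(Y)$ be the subalgebra of the algebra of all maps $\{0,1\}^n\to Y$ generated by those maps which depend on at most $d$ coordinates. A map $f\co X\to Y$ between algebras, possibly of different types, \emph{has degree $\le d$} if $f\circ q\in C^n_d(Y)$ for all $n$ and all $q\in C^n_1(X)$.
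\end{defi}

Suppose that $Y$ is a group, and order the subsets of $\{1,\dots,n\}$ by increasing cardinality. Every map $q\co\{0,1\}^n\to Y$ can be written uniquely as an ordered product
\begin{equation}\label{nf}
q(\e)=\prod_S y_S^{\,\e_S},\qquad y_S\in Y.
\end{equation}
Indeed, the equations $q(S)=\prod_{T\subset S}y_T$ determine the $y_S$ successively. They also show that the $y_S$ lie in the subgroup generated by the values of $q$. It follows that $C^n_d(Y)$ is generated by the maps $y^{\e_S}$ with $y\in Y$ and $|S|\le d$.

\begin{prop}\label{formal}
Let $X,W$ be algebras and let $Y$ be a group.
\begin{enumerate}
\item The maps $X\to Y$ of degree $\le d$ form a group under pointwise multiplication. Constant maps and homomorphisms have degree $\le1$.
\item If $f\co X\to Y$ has degree $\le d$ and $g\co Y\to W$ has degree $\le e$, then $g\circ f$ has degree $\le de$.
\item If $\pi\co X'\to X$ is a surjective homomorphism and $f\circ\pi$ has degree $\le d$, then $f$ has degree $\le d$.
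\item If $X$ is a group and $Y$ is abelian, then $f\co X\to Y$ has degree $\le d$ if and only if its linear extension $\bar f\co\Z[X]\to Y$ vanishes on $I(X)^{d+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) is clear, and (3) holds because $C^n_1(X')\to C^n_1(X)$ is onto.

For (2), let $q\in C^n_1(X)$ and write $f\circ q=\prod_{j=1}^Ny_j^{\e_{S_j}}$ with $|S_j|\le d$. The map $q'(\eta)=\prod_jy_j^{\eta_j}$ belongs to $C^N_1(Y)$, so $g\circ q'\in C^N_e(W)$. Substituting $\eta_j=\e_{S_j}$ gives $g\circ f\circ q\in C^n_{de}(W)$.

For (4), an element of $C^n_1(X)$ has the form $q=\prod_jx_j^{\eta_j}$ with each $\eta_j$ among $1,\e_1,\dots,\e_n$. In $\Z[X]$ it equals $\prod_j(1+\eta_j(x_j-1))$. If $\bar f$ kills $I(X)^{d+1}$, then $f\circ q$ is a sum of terms each involving at most $d$ of the $\eta_j$. Conversely, the alternating sum of the values of any element of $C^{d+1}_d(Y)$ is zero. For $f\circ q$ with $q=\prod_{j=1}^{d+1}x_j^{\e_j}$, this sum is $\pm\bar f(\prod_j(x_j-1))$.
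\end{proof}

So we recover Passi's notion when the target is abelian. In particular, by Newton's formula, the maps of degree $\le d$ from $\Z^s$ to an abelian group are the sums
$$\sum_{\nu_1+\dots+\nu_s\le d}\binom{x_1}{\nu_1}\cdots\binom{x_s}{\nu_s}\,y_\nu .$$
Those with values in $\Z$ are the integer-valued polynomials of degree $\le d$.

\begin{defi}
A map from an algebra $X$ to a group $Y$ is \emph{cyclic of degree $\le d$} if it has the form $x\mapsto u^{P(x)}$, where $u\in Y$ and $P\co X\to\Z/o(u)$ has degree $\le d$.
\end{defi}

A product of such maps has degree $\le d$, whatever the number of factors. We use this, and the other parts of Proposition \ref{formal}, without further mention.

\subsection{Maps with values in nilpotent groups}

\begin{lm}\label{normalform}
Let $Y$ be a group of class $\le c$ and let $q\in C^n_d(Y)$. Then $y_S=1$ in \eqref{nf} whenever $|S|>cd$.
\end{lm}

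\begin{proof}
Let $\Gamma_m$ be the group generated by the maps $y^{\e_S}$ with $|S|\ge m$ and $y\in\gamma_{\lceil |S|/d\rceil}(Y)$. Then $C^n_d(Y)\subset\Gamma_0$ and $\Gamma_{cd+1}=1$. The formula
$$[y^{\e_S},z^{\e_T}]=[y,z]^{\e_{S\cup T}}$$
shows that each $\Gamma_m$ is normal in $\Gamma_0$. It also shows that generators attached to two different sets of cardinality $m$ commute modulo $\Gamma_{m+1}$. Hence every element of $\Gamma_m$ is an ordered product $\prod_{|S|=m}y_S^{\e_S}$ followed by an element of $\Gamma_{m+1}$. Apply this for $m=0,\dots,cd$.
\end{proof}

\begin{cor}\label{sub}
Let $Y$ be a group of class $\le c$.
\begin{enumerate}
\item If $n>cd$ and $q\in C^n_d(Y)$ is trivial at all vertices other than $(1,\dots,1)$, then $q$ is trivial.
\item If $f\co X\to Y$ has degree $\le d$ and takes its values in a subgroup $H$, then $f\co X\to H$ has degree $\le cd$.\hfill$\Box$
\end{enumerate}
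\end{cor}

\begin{cor}\label{taylor}
Let $Y$ be a group of class $\le c$. Every map $\Z^s\to Y$ of degree $\le d$ is a finite product of maps $u^{R(x)}$, where $u\in Y$ and $R$ is an integer-valued polynomial of degree $\le c!\,d$.
\end{cor}

\begin{proof}
By Newton's formula the map agrees modulo $\gamma_2(Y)$ with such a product in which the polynomials have degree $\le d$. The quotient has degree $\le cd$ as a map to $\gamma_2(Y)$, a group of smaller class. Use induction on $c$.
\end{proof}

\section{Study of periodic polynomials and of powers}

In this section $p$ is a prime, and for $\ell\ge1$ we write $v(\ell)=\lfloor\log_p\ell\rfloor$. The inequality $p^{v(\ell)}\le\ell$ will make all our estimates independent of $p$.

\subsection{Integer-valued polynomials}
If $1\le h\le\ell$ and $n\ge v(\ell)$, then for every integer $y$
\begin{equation}\label{binom}
\binom{p^ny}{h}=\frac{p^ny}{h}\binom{p^ny-1}{h-1}\equiv0\pmod{p^{n-v(\ell)}}.
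\end{equation}
Combining this with the formulas of Newton and Vandermonde, one variable at a time, we obtain the following.

\begin{lm}\label{cong}
Let $R$ be an integer-valued polynomial of degree $\le\ell$ on $\Z^s$, and let $n\ge v(\ell)$. Then $R(x+\lambda)\equiv R(x)$ modulo $p^{n-v(\ell)}$ for all $x\in\Z^s$ and $\lambda\in p^n\Z^s$.\hfill$\Box$
\end{lm}

\begin{exple}\label{carry}
For $k\ge1$, a map $\Z\to\Z/p$ of degree $<p^k$ has period $p^k$, by Lemma \ref{cong}. Hence the last $p$-adic digit of an element of $\Z/p^{k+1}$, that is, the coefficient of $p^k$, is a function of degree at least $p^k$. For the same reason, every section of $\Z/p^{k+1}\to\Z/p^k$ and every left inverse of the embedding $\Z/p\to\Z/p^{k+1}$ has degree at least $p^k$.
\end{exple}

Next we construct polynomials with prescribed carries. For $s\ge1$, $b\ge0$ and $\alpha\in\{0,\dots,p^b-1\}^s$, let $\chi_\alpha\co\Z^s\to\{0,1\}$ be the characteristic function of $\alpha+p^b\Z^s$.

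\begin{lm}\label{w}
With this notation the following hold.
\begin{enumerate}
\item For $m\ge0$ there is an integer-valued polynomial $\varphi_\alpha$ of degree $<sp^{b+m}$ such that $\varphi_\alpha\equiv\chi_\alpha$ modulo $p^{m+1}$.
\item For $a\ge0$ and $1\le j\le s$ there is an integer-valued polynomial $w_{j,\alpha}$ of degree $\le s^2p^{a+3b}$ such that
$$w_{j,\alpha}(x+\lambda)-w_{j,\alpha}(x)\equiv\chi_\alpha(x)\,\frac{\lambda_j}{p^b}\pmod{p^{k+a}}$$
whenever $p^k>sp^b$, $x\in\Z^s$ and $\lambda=(\lambda_1,\dots,\lambda_s)\in p^k\Z^s$.
\end{enumerate}
\end{lm}

\begin{proof}
Put $u(x)=\prod_{j=1}^s\binom{x_j-\alpha_j-1}{p^b-1}$, a polynomial of degree $<sp^b$. Modulo $p$ the function $\binom{y}{p^b-1}$ has period $p^b$. On $\{0,\dots,p^b-1\}$ it is the characteristic function of $p^b-1$. So $u\equiv\chi_\alpha$ modulo $p$.

Recall that a congruence modulo $p^i$ with $i\ge1$ implies a congruence of $p$-th powers modulo $p^{i+1}$. Hence $\varphi_\alpha=u^{p^m}$ satisfies (1).

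For (2), let $v'=v(sp^b)$, take $m=a+b+v'$, and put
$$w_{j,\alpha}(x)=\varphi_\alpha(x)\,\frac{x_j-\alpha_j}{p^b}.$$
This is an integer, because for each $x$ one of $\varphi_\alpha(x)$ and $x_j-\alpha_j$ is divisible by $p^b$. Its degree is at most $sp^{b+m}\le s^2p^{a+3b}$.

If $p^k>sp^b$, then $k>v'\ge b$. Lemma \ref{cong} gives $u(x+\lambda)\equiv u(x)$ modulo $p^{k-v'}$, whence $\varphi_\alpha(x+\lambda)\equiv\varphi_\alpha(x)$ modulo $p^{k+a+b}$. Now
$$w_{j,\alpha}(x+\lambda)-w_{j,\alpha}(x)=\frac{\varphi_\alpha(x+\lambda)-\varphi_\alpha(x)}{p^b}\,(x_j+\lambda_j-\alpha_j)+\varphi_\alpha(x)\frac{\lambda_j}{p^b}.$$
The first term is divisible by $p^{k+a}$. The second is congruent to $\chi_\alpha(x)\lambda_j/p^b$ modulo $p^{m+1+k-b}$, and $m+1+k-b>k+a$.
\end{proof}

\subsection{Powers in nilpotent groups}
The Hall--Petresco formula \cite[\S6]{Hall} states that for elements $z_1,\dots,z_r$ of a group and $m\ge1$,
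\begin{equation}\label{HP}
z_1^m\cdots z_r^m=(z_1\cdots z_r)^m\prod_{i=2}^m h_i^{\binom mi}\quad\text{with }h_i\in\gamma_i(\langle z_1,\dots,z_r\rangle).
\end{equation}
The first part of the next lemma is standard. The second is Blackburn's lemma \cite{Bla}, supplemented by a congruence which is essential for us.

\begin{lm}\label{powers}
Let $H$ be a group of class $\le c$.
\begin{enumerate}
\item If $H$ is generated by elements of order dividing $p^k$, then its exponent divides $p^{k+c\,v(c)}$.
\item If $n\ge t\ge c\,v(c)$ and $z_1,\dots,z_r\in H$, then there is $y\in H$ such that
$$z_1^{p^n}\cdots z_r^{p^n}=y^{p^{n-t}}\quad\text{and}\quad y\equiv(z_1\cdots z_r)^{p^t}\bmod\gamma_2(H).$$
\end{enumerate}
\end{lm}

\begin{proof}
Write $v=v(c)$.

(1) Let $\Sigma$ be the set of all elements of order dividing $p^k$. We show by descending induction on $j$ that $\gamma_j(H)$ has exponent dividing $m=p^{k+(c-j+1)v}$. This is trivial for $j=c+1$.

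Assume the claim for $j+1$. By \eqref{binom} and \eqref{HP} we have $(xy)^m=x^my^m$ for $x\in H$ and $y\in\gamma_j(H)$. So it suffices to check that $\gamma_j(H)$ has generators killed by $m$. For $j=1$ take $\Sigma$. For $j>1$ take the commutators $y=x^{-1}u^{-1}xu$ with $x\in\Sigma$ and $u\in\gamma_{j-1}(H)$. Both $x$ and $xy$ lie in $\Sigma$, so $y^m=1$.

(2) We show that if $H$ has class $\le h\le c$, then the assertion holds for $t=(h-1)v$. Larger values of $t$ follow on replacing $y$ by a power. The case $h=1$ is clear.

For $h\ge2$ put $z=z_1\cdots z_r$. By \eqref{binom} and \eqref{HP}, the product $z_1^{p^n}\cdots z_r^{p^n}$ is the product of the $p^{n-v}$-th powers of $z^{p^v}$ and of certain elements of $\gamma_2(H)$. These all lie in $\langle z\rangle\gamma_2(H)$, which has class $\le h-1$. The induction hypothesis, applied in this subgroup, provides $y$.
\end{proof}

\subsection{The values of a periodic map}

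\begin{lm}\label{orders}
Let $Y$ be a group of class $\le c$, and let $f\co\Z/p^k\to Y$ be a map of degree $\le d$ with $f(0)=1$. Put $c'=c(cd+1)+1$. Then each value of $f$ is a product of elements of order dividing $p^{k+c'v(c')}$.
\end{lm}

\begin{proof}
Let $W$ be the group of all maps $\Z/p^k\to Y$ of degree $\le d$. The cyclic group $\langle\tau\rangle$ of order $p^k$ acts on $W$ by translation. Let $W_j\subset W$ consist of the maps with values in $\gamma_j(Y)$.

The group $W$ centralizes $W_j/W_{j+1}$. By Corollary \ref{sub}(2), this quotient embeds in the group of maps $\Z/p^k\to\gamma_j(Y)/\gamma_{j+1}(Y)$ of degree $\le cd$. It is therefore killed by $(\tau-1)^{cd+1}$. Consequently $W\rtimes\langle\tau\rangle$ has class $\le c'$.

The element $(f\tau f^{-1})\tau^{-1}$ is a product of two elements of order dividing $p^k$. By Lemma \ref{powers}(1), its order divides $p^{k+c'v(c')}$. But this element is the map $x\mapsto f(x)f(x+1)^{-1}$. Since $f(0)=1$, the values of this map generate the same subgroup as those of $f$.
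\end{proof}

\section{Decomposition of polynomial maps on abelian groups}

This section is devoted to the following result.

\begin{thm}\label{decomp}
For all $c,d\ge1$ there is an integer $N(c,d)$ with the following property. Every map of degree $\le d$ from a finitely generated abelian group to a group of class $\le c$ is a finite product of cyclic maps of degree $\le N(c,d)$. One can take $N(c,d)=(c')^{78c^3c'}$, where $c'=c(cd+1)+1$.
\end{thm}

For a free abelian group this is Corollary \ref{taylor}. In general the factors given by that corollary are not periodic, even though their product is. We first repair this when all the orders involved are close to each other.

\subsection{The case of a single scale}

\begin{prop}\label{scale}
Let $p$ be a prime, let $s\ge1$ and $k,a\ge0$, and let
$$A=\Z/p^{k_1}\times\dots\times\Z/p^{k_s}\quad\text{with}\quad k\le k_j\le k+a.$$
Let $H$ be a group of class $\le c$, of derived length $\le\delta$, and of exponent dividing $p^{k+a}$. Let $K\ge\max(2,s,p^a,c^c)$. Then every map $r\co A\to H$ of degree $\le d$ is a finite product of cyclic maps of degree $\le(K^4d)^{6^\delta}$.
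\end{prop}

\begin{proof}
We use induction on $\delta$, the case $\delta=0$ being trivial. It suffices to find a product $D$ of cyclic maps $A\to H$ of degree $\le K^{17}d^6$ which agrees with $r$ modulo $\gamma_2(H)$. Indeed, $D^{-1}r$ then has degree $\le K^{18}d^6$ as a map to $\gamma_2(H)$, by Corollary \ref{sub}(2), and $K^4\cdot K^{18}d^6\le(K^4d)^6$.

Put
$$\ell=c!\,d,\qquad v=v(\ell),\qquad t=c\,v(c),\qquad b=a+2v+t.$$
Then $\ell\le Kd$ and $p^b\le K^4d^2$, so that $s^3p^{2a+3b}\le K^{17}d^6$.
\medskip

\noindent\emph{First case: $p^k\le sp^b$.} Apply Lemma \ref{w}(1) with both of its parameters $b$ and $m$ equal to $k+a$. It shows that every map $A\to\Z/p^{k+a}$ has degree at most $sp^{2(k+a)}\le s^3p^{2a+2b}$. Let $1_y\co A\to\Z/p^{k+a}$ be the characteristic function of $y\in A$. Then $r(x)=\prod_{y\in A}r(y)^{1_y(x)}$, and we take $D=r$.
\medskip

\noindent\emph{Second case: $p^k>sp^b$.} Regard $r$ as a map on $\Z^s$ with periods $\lambda^{(j)}=p^{k_j}e_j$, where $e_1,\dots,e_s$ is the standard basis. By Corollary \ref{taylor},
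$$r(x)=\prod_iu_i^{R_i(x)}$$
with $u_i\in H$ and with integer-valued polynomials $R_i$ of degree $\le\ell$. By Lemma \ref{cong} we can write
$$R_i(x+\lambda^{(j)})-R_i(x)=p^{k-v}m_{ij}(x),$$
where $m_{ij}$ is integer-valued of degree $\le\ell$. Since $b-v\ge a+v$, the same lemma shows that $p^{k-v}m_{ij}(x)$ modulo $p^{k+a}$ depends only on $x$ modulo $p^b$.

Put $t_j=b-v-(k_j-k)$. Then
$$t_j\ge t\quad\text{and}\quad(k-v)-t_j=k_j-b>0.$$
With the polynomials $w_{j,\alpha}$ of Lemma \ref{w}(2), define
$$R_i'=R_i-\sum_{j,\alpha}p^{t_j}m_{ij}(\alpha)\,w_{j,\alpha}.$$
For $x\in\alpha+p^b\Z^s$ we have, modulo $p^{k+a}$,
$$R'_i(x+\lambda^{(j)})-R'_i(x)\equiv p^{k-v}m_{ij}(x)-p^{t_j}m_{ij}(\alpha)\,p^{k_j-b}\equiv0.$$
Hence $u_i^{R_i'}$ is a cyclic map defined on $A$.

It remains to compensate for the terms subtracted from the $R_i$, and here we use the periodicity of $r$. Fix $j$ and $\alpha$. The equation $r(\alpha+\lambda^{(j)})=r(\alpha)$ reads
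$$\prod_iu_i^{R_i(\alpha)}\big(u_i^{m_{ij}(\alpha)}\big)^{p^{k-v}}=\prod_iu_i^{R_i(\alpha)}.$$
Moving the factors $u_i^{R_i(\alpha)}$ to the right, we find that $\prod_iz_i^{p^{k-v}}=1$, where $z_i$ is a conjugate of $u_i^{m_{ij}(\alpha)}$. Apply Lemma \ref{powers}(2) with $n=k-v$ and with $t_j$ in place of $t$. It provides $y_{j,\alpha}\in H$ such that
$$y_{j,\alpha}^{\,p^{k_j-b}}=1\quad\text{and}\quad y_{j,\alpha}\equiv\prod_iu_i^{p^{t_j}m_{ij}(\alpha)}\bmod\gamma_2(H).$$
By the first relation and Lemma \ref{w}(2), the map $y_{j,\alpha}^{w_{j,\alpha}}$ is invariant under all the periods, so it is a cyclic map defined on $A$. By the second relation,
$$D=\prod_iu_i^{R_i'}\cdot\prod_{j,\alpha}y_{j,\alpha}^{w_{j,\alpha}}$$
agrees with $r$ modulo $\gamma_2(H)$. All its factors have degree at most $\max(\ell,s^2p^{a+3b})\le K^{17}d^6$.
\end{proof}

\subsection{Reduction by cross-effects}
Let $A=\bigoplus_{j=1}^nA_j$ be an abelian group. For $S\subset\{1,\dots,n\}$, let $\pi_S$ be the projection of $A$ onto $A_S=\bigoplus_{j\in S}A_j$. We say that a map $r$ from $A$ to a group is \emph{of type $S$} if $r=r\circ\pi_S$ and if $r(x)=1$ whenever $x_j=0$ for some $j\in S$.

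\begin{lm}\label{cross}
Every map of degree $\le d$ from $A$ to a group of class $\le c$ is a product of maps $r_S$ of degree $\le d$, where $r_S$ is of type $S$ and $|S|\le cd$.
\end{lm}

\begin{proof}
Order the subsets by increasing cardinality. Suppose that $r$ is trivial on $A_T$ for all $T$ preceding $S$. Then $r_S=r\circ\pi_S$ is of type $S$ and of degree $\le d$. Moreover $r_S^{-1}r$ is trivial on $A_S$ and on all the preceding $A_T$. By induction we obtain a factorization indexed by all subsets $S$.

For $x\in A$, the map $\e\mapsto r_S(\sum_{j\in S}\e_jx_j)$ on $\{0,1\}^S$ is trivial except possibly at the top vertex, where its value is $r_S(x)$. So $r_S$ is trivial if $|S|>cd$, by Corollary \ref{sub}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
Write the source as a direct sum of cyclic groups, each infinite or of prime power order. By Lemma \ref{cross} we may assume that the source is $A=A_1\times\dots\times A_s$ with $s\le cd$, and that the given map $r$ is trivial whenever one coordinate vanishes. If all the $A_j$ are infinite, Corollary \ref{taylor} applies.

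Otherwise, let $p^k$ be the smallest order of a finite factor, say of $A_1$. Let $H$ be the subgroup generated by the values of $r$. Apply Lemma \ref{orders} to the maps $x_1\mapsto r(x_1,x_2,\dots,x_s)$, and then Lemma \ref{powers}(1). We find that the exponent of $H$ divides $p^{k+a_0}$, where $a_0=c'v(c')+c\,v(c)$.

As a map to $H$, the map $r$ has degree $\le cd$. Put $\ell=c!\,cd$ and $a=a_0+v(\ell)$. By Corollary \ref{taylor} and Lemma \ref{cong}, the pull-back of $r$ to $\Z^s$ has period $p^{k+a}$ in each variable.

If some $A_j$ is finite of order prime to $p$, then $r$ does not depend on $x_j$, and so is trivial. If not, $r$ factors through
$$A/p^{k+a}A=\prod_j\Z/p^{k_j},\qquad k\le k_j\le k+a.$$
We have $p^a\le(c')^{2c'}\ell\le(c')^{3c'}$. So Proposition \ref{scale} applies with $K=(c')^{3c'}$ and with degree $cd$. The derived length $\delta$ of $H$ is at most $1+\log_2c$, whence $6^\delta\le6c^3$. Thus $r$ is a product of cyclic maps of degree at most $(K^4cd)^{6c^3}\le(c')^{78c^3c'}$.
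\end{proof}

\section{Polynomial coordinates on nilpotent groups}

We can now establish the main result. Define
$$d(1)=1,\qquad d(c)=c\,N(c,1)\,d(c-1)\quad(c\ge2).$$
Since $\log N(c,1)=O(c^5\log c)$, we have $\log d(c)=O(c^6\log c)$.

\begin{thm}\label{main}
Let $G$ be a finitely generated nilpotent group of class $\le c$. There are elements $g_1,\dots,g_m\in G$ and maps $P_i\co G\to\Z/o(g_i)$ of degree $\le d(c)$ such that
$$x=g_1^{P_1(x)}\cdots g_m^{P_m(x)}\quad\text{for all }x\in G.$$
\end{thm}

\subsection{Proof of the theorem}
The induction step rests on the following construction, which replaces a central extension by an abelian one. Abelian groups are written additively.

\begin{lm}\label{step}
Let $c\ge2$ and assume Theorem \ref{main} in class $c-1$. Let $G$ be finitely generated of class $\le c$, and put $Z=\gamma_c(G)$. Then there are a finitely generated abelian group $B$ containing $Z$, finite if $G$ is, and maps
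$$G\xrightarrow{\ J\ }B\xrightarrow{\ \rho\ }G$$
of degrees $\le c\,d(c-1)$ and $\le1$ respectively, such that $\rho\circ J=\mathrm{id}_G$ and
$$J(zx)=z+J(x),\qquad\rho(z+b)=z\rho(b)\qquad(z\in Z,\ x\in G,\ b\in B).$$
\end{lm}

\begin{proof}
Let $\pi\co G\to Q=G/Z$ be the projection. By hypothesis $\mathrm{id}_Q=\prod_{i=1}^mq_i^{P_i}$, where $P_i\co Q\to\Z/n_i$ has degree $\le d(c-1)$ and $n_i=o(q_i)$. Choose lifts $u_i\in G$ of the $q_i$, and put $z_i=u_i^{n_i}\in Z$. Define
$$B=(Z\oplus\Z^m)/\langle(z_i,-n_ie_i)\mid1\le i\le m\rangle.$$
Then $Z$ embeds in $B$, with quotient $\bigoplus_i\Z/n_i$. Since the $z_i$ are central, the formula
$$\rho(z,y)=z\,u_1^{y_1}\cdots u_m^{y_m}$$
defines a map on $B$. It has degree $\le1$, because on $Z\oplus\Z^m$ it is a product of homomorphisms. Clearly it is $Z$-equivariant.

Consider the central product
\begin{equation}\label{hatG}
\widehat G=(G\times B)/\{(z,-z)\mid z\in Z\},
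\end{equation}
whose elements we write as $[x,b]$. It has class $\le c$, and it contains $B$ as a central subgroup with quotient $Q$. The element $\hat u_i=[u_i,-e_i]$ lifts $q_i$ and satisfies $\hat u_i^{\,n_i}=[z_i,-z_i]=1$. We may therefore define
$$J(x)=[x,0]\cdot\Big(\prod_i\hat u_i^{\,P_i(\pi x)}\Big)^{-1}.$$
This is a map $G\to\widehat G$ of degree $\le d(c-1)$ whose image in $Q$ is trivial. So it takes its values in $B$, and as a map to $B$ it has degree $\le c\,d(c-1)$, by Corollary \ref{sub}(2). It is $Z$-equivariant.

Finally, let $y\in\Z^m$ represent $(P_i(\pi x))_i$. Then $J(x)=(z,y)$ with $z=x(\prod_iu_i^{y_i})^{-1}$. Hence $\rho(J(x))=x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $c=1$, write $G$ as a direct sum of cyclic groups. For $c\ge2$ use induction, and take $J$ and $\rho$ from Lemma \ref{step}. By Theorem \ref{decomp}, the map $\rho$ is a product of cyclic maps of degree $\le N(c,1)$. Composing with $J$ exhibits $\mathrm{id}_G$ as a product of cyclic maps of degree $\le N(c,1)\,c\,d(c-1)=d(c)$.
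\end{proof}

\begin{cor}\label{retract}
Let $G$ be a finitely generated group of class $\le c$.
\begin{enumerate}
\item There are a finitely generated abelian group $A$, finite if $G$ is, and maps $G\to A\to G$ of degrees $\le d(c)$ and $\le1$ whose composite is the identity.
\item Every map of degree $\le e$ from an algebra to $G$ is a finite product of cyclic maps of degree $\le e\,d(c)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $A=\bigoplus_i\Z/o(g_i)$ with the maps $(P_i)_i$ and $y\mapsto\prod_ig_i^{y_i}$. For (2), write the given map $f$ as $\prod_ig_i^{P_i\circ f}$.
\end{proof}

\subsection{Polynomial sections and cocycles}

\begin{thm}\label{sections}
Let $\pi\co G\to Q$ be a surjective homomorphism with kernel $L$, where $Q$ is finitely generated of class $\le c$. Suppose that over every cyclic subgroup of $Q$ the map $\pi$ has a section of degree $\le e$. This holds with $e=1$ if every element of $Q$ lifts to an element of the same order.
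\begin{enumerate}
\item The map $\pi$ has a section of degree $\le e\,d(c)$.
\item If $G$ also has class $\le c$, there is a map $G\to L$ of degree $\le e'=c\,e\,d(c)$ which is the identity on $L$. Consequently
$$\Z[L]\cap I(G)^{e'n+1}\subset I(L)^{n+1}\quad\text{for all }n\ge1.$$
\end{enumerate}
\end{thm}

\begin{proof}
Write $\mathrm{id}_Q=\prod_iq_i^{P_i}$ as in Theorem \ref{main}. Let $\sigma_i$ be a section of degree $\le e$ over $\langle q_i\rangle$. Then $\sigma(x)=\prod_i\sigma_i(q_i^{P_i(x)})$ is a section of degree $\le e\,d(c)$. Multiplying by a constant, we may assume that $\sigma(1)=1$.

For (2), use the map $x\mapsto x\,\sigma(\pi x)^{-1}$ and Corollary \ref{sub}(2). Its composite with $L\to\Z[L]/I(L)^{n+1}$ has degree $\le e'n$. The linear extension of this composite kills $I(G)^{e'n+1}$, and it restricts to the canonical projection on $\Z[L]$.
\end{proof}

The hypothesis of the theorem is necessary for the existence of a section of degree $\le e$, and by Example \ref{carry} it is not automatic.

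\begin{cor}
Let $Q$ be finitely generated of class $\le c$, and let $B$ be any abelian group, with trivial action. A class in $H^2(Q,B)$ which vanishes on all cyclic subgroups is represented by a cocycle $Q\times Q\to B$ of degree $\le(c+1)d(c)$.
\end{cor}

\begin{proof}
The corresponding central extension has class $\le c+1$, and it has a section $\sigma$ of degree $\le d(c)$. Apply Corollary \ref{sub}(2) to $\sigma(x)\sigma(y)\sigma(xy)^{-1}$.
\end{proof}

\subsection{Stable linearization}

\begin{thm}\label{stable}
Let $G$ be a finitely generated group of class $\le c$. There are finitely generated abelian groups $A$ and $A'$, finite if $G$ is, and a bijection $\Phi\co G\times A\to A'$ such that $\Phi$ and $\Phi^{-1}$ have degree $\le\prod_{j=2}^cj\,d(j-1)$.
\end{thm}

\begin{proof}
The case $c=1$ is trivial. For $c\ge2$ we use the notation of Lemma \ref{step} and the group $\widehat G$ of \eqref{hatG}. Write $\bar b$ for the class of $b\in B$ in $\bar B=B/Z$.

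By the equivariance of $\rho$, the formulas
$$[x,b]\mapsto(x\rho(b),\bar b),\qquad(x,\bar b)\mapsto[x\rho(b)^{-1},b]$$
define mutually inverse maps between $\widehat G$ and $G\times\bar B$. By the equivariance of $J$, the formulas
$$[x,b]\mapsto(\pi x,J(x)+b),\qquad(\pi x,b)\mapsto[x,b-J(x)]$$
define mutually inverse maps between $\widehat G$ and $Q\times B$. Degrees can be computed after pulling back to $G\times B$. So the first two maps have degree $\le1$, and the last two have degree $\le c\,d(c-1)$.

By induction there is a suitable bijection $Q\times A_1\to A_1'$. The composite
$$G\times\bar B\times A_1\longrightarrow Q\times B\times A_1\longrightarrow A_1'\times B$$
has the required properties.
\end{proof}

\section{Application to pointed algebraic theories}

Let $\C$ be the variety of models of a pointed algebraic theory, and let $E$ be its free object of rank one. We assume that $E$ has a comultiplication with counit. In other words, the theory has a binary operation $+$ with $x+0=x=0+x$; it need be neither associative nor commutative. If the theory has a Mal'cev operation $m$, one can take $x+y=m(x,0,y)$.

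Following \cite{HV}, let $U_E(X)=\Z[X]/\Z[0]$. Let $T_nU_E(X)$ be the quotient of $U_E(X)$ by the image of the $(n+1)$-st cross-effect of $U_E$ under the folding map $\nabla\co X^{\vee(n+1)}\to X$. We call the elements of $C^n_1(X)$ the \emph{$n$-cubes} of $X$.

\begin{defi}
An algebra $X$ is \emph{nilpotent of class $\le c$} if any two $(c+1)$-cubes of $X$ which agree at all vertices but one are equal.
\end{defi}

For groups this is the usual notion, by Corollary \ref{sub}(1) and the commutator formula in the proof of Lemma \ref{normalform}. For Mal'cev algebras it is the notion known as $c$-supernilpotence \cite{AM,Opr}. An algebra which admits an injective map of degree $\le n$ to an abelian group is nilpotent of class $\le n$, since the alternating sum of such a map over an $(n+1)$-cube vanishes. The next theorem contains a converse.

\begin{thm}\label{theories}
Let $X\in\C$ be finite and nilpotent of class $\le c$, and put $n=c\,d(c)$.
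\begin{enumerate}
\item There are a finite abelian group $A$ and maps $J\co X\to A$ and $R\co A\to X$, of degrees $\le n$ and $\le1$, such that $R\circ J=\mathrm{id}_X$.
\item If $X$ is identified with $J(X)$, every operation $X^r\to X$ of the theory is the restriction of a map $A^r\to A$ of degree $\le n$.
\item The canonical map $X\to T_nU_E(X)$ has a left inverse of degree $\le1$.
\end{enumerate}
\end{thm}

We reduce this to the case of groups by means of the translations $\lambda_a\co x\mapsto a+x$. The argument is modelled on the construction of the structure group in \cite{HK}; for the nilpotency of the translation group of a loop, see also \cite{SS}.

\subsection{The group of translations}

\begin{prop}\label{transl}
Let $X\in\C$ be finite and nilpotent of class $\le c$. Then the $\lambda_a$ are permutations of $X$, and they generate a group $M$ of class $\le c$. The map $X\to M$, $a\mapsto\lambda_a$, has degree $\le c$. The map $M\to X$, $\mu\mapsto\mu(0)$, is a left inverse of it and has degree $\le1$.
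\end{prop}

\begin{proof}
Cubes are stable under restriction to faces, addition of dummy coordinates and permutation of coordinates. In particular, for every $n>c$, two $n$-cubes which agree at all vertices but one are equal.

Call a family $(\mu_\e)$ of self-maps of $X$, indexed by $\{0,1\}^n$, \emph{admissible} if for all $n'\ge0$ and every $(n+n')$-cube $q$, the map $(\e,\eta)\mapsto\mu_\e(q(\e,\eta))$ is a cube. Admissible families are stable under pointwise composition and under the three operations above. For restriction to a face, one first extends the given cube by dummy coordinates.

If $q$ is an $n$-cube, then $(\lambda_{q(\e)})$ is admissible, because cubes form a subalgebra. Since $\lambda_0=\mathrm{id}$, the families $\lambda_a^{\e_i}$ are therefore admissible. Hence
$$\e\mapsto\lambda_a^{\e_1+\dots+\e_{c+1}}(x)$$
is a cube for every $x\in X$. If $\lambda_a(x)=\lambda_a(y)$, the cubes attached to $x$ and $y$ agree away from the origin, so $x=y$. Thus $\lambda_a$ is a permutation.

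As $M$ is finite, each of its elements is a product of translations. For the same reason, the admissible families $\{0,1\}^n\to M$ form a group. This group contains $C^n_1(M)$. Applying it to the constant cube $0$ shows that $\mu\mapsto\mu(0)$ has degree $\le1$. Moreover $\lambda_a(0)=a$.

If $n>c$ and $\mu^{\e_1\cdots\e_n}$ is admissible, then $\mu=1$, as one sees by applying this family to constant cubes. The iterated commutator of the families $\mu_1^{\e_1},\dots,\mu_{c+1}^{\e_{c+1}}$ is of this form, with $\mu=[\mu_1,\dots,\mu_{c+1}]$. So $M$ has class $\le c$.

Finally, write an admissible family in the form \eqref{nf}, as $\prod_S\mu_S^{\e_S}$. We claim that each factor is admissible. Suppose that the factors preceding $S$ are, and remove them. The remaining family is admissible, and its restriction to the face on which $\e_j=0$ for all $j\notin S$ is $\mu_S^{\e_S}$. This proves the claim. By the previous paragraph, $\mu_S=1$ for $|S|>c$. Hence all admissible families lie in $C^n_c(M)$. This applies to $(\lambda_{q(\e)})$ for every cube $q$, so $a\mapsto\lambda_a$ has degree $\le c$.
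\end{proof}

\subsection{Proof of Theorem \ref{theories}}
Apply Corollary \ref{retract}(1) to the group $M$ of Proposition \ref{transl}. The composites $X\to M\to A$ and $A\to M\to X$ prove (1). After translating in $A$ we may assume that $J(0)=0$.

For (2), let $\omega\co X^r\to X$ be an operation. The map
$$(a_1,\dots,a_r)\mapsto\omega(Ra_1,\dots,Ra_r)$$
sends cubes of $A^r$ to cubes of $X$. Its composite with $J$ therefore has degree $\le n$, and it extends $\omega$.

For (3), let $p_S$ be the endomorphism of $X^{\vee(n+1)}$ which is the identity on the summands indexed by $S$ and is zero on the others. The $(n+1)$-st cross-effect of $U_E$ is the image of the idempotent $\sum_S(-1)^{n+1-|S|}U_E(p_S)$. So $T_nU_E(X)$ is the quotient of $U_E(X)$ by the alternating sums of the maps
$$S\mapsto\nabla p_S(\xi),\qquad\xi\in X^{\vee(n+1)}.$$
Such a map depends homomorphically on $\xi$. When $\xi$ lies in the $i$-th summand, it depends only on the $i$-th coordinate. Hence it is always an $(n+1)$-cube. As $J$ has degree $\le n$ and $J(0)=0$, it follows that $J$ extends to a homomorphism $T_nU_E(X)\to A$. The composite of this homomorphism with $R$ is the required left inverse.\hfill$\Box$

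\begin{thebibliography}{99}

\bibitem{Aic} E.~Aichinger, \emph{Bounding the free spectrum of nilpotent algebras of prime power order}, Israel J. Math. \textbf{230} (2019), 919--947.

\bibitem{AM} E.~Aichinger and N.~Mudrinski, \emph{Some applications of higher commutators in Mal'cev algebras}, Algebra Universalis \textbf{63} (2010), 367--403.

\bibitem{BM} L.~Bartholdi and R.~Mikhailov, \emph{Group and Lie algebra filtrations and homotopy groups of spheres}, arXiv:1805.10894.

\bibitem{Bla} N.~Blackburn, \emph{Conjugacy in nilpotent groups}, Proc. Amer. Math. Soc. \textbf{16} (1965), 143--148.

\bibitem{EML} S.~Eilenberg and S.~Mac Lane, \emph{On the groups $H(\Pi,n)$. II. Methods of computation}, Ann. of Math. (2) \textbf{60} (1954), 49--139.

\bibitem{GHV} L.~Geenis, M.~Hartl and T.~Van der Linden, \emph{Two-step nilpotent varieties as categories of modules over a square ring}, arXiv:2611.09465.

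\bibitem{GTZ} B.~Green, T.~Tao and T.~Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. (2) \textbf{176} (2012), 1231--1372, Appendix B.

\bibitem{Hall} P.~Hall, \emph{The Edmonton notes on nilpotent groups}, Queen Mary College Mathematics Notes, London, 1969.

\bibitem{HMP} M.~Hartl, R.~Mikhailov and I.~B.~S. Passi, \emph{Dimension quotients}, arXiv:0803.3290.

\bibitem{HV} M.~Hartl and C.~Vespa, \emph{Quadratic functors on pointed categories}, Adv. Math. \textbf{226} (2011), 3927--4010.

\bibitem{HK} B.~Host and B.~Kra, \emph{Parallelepipeds, nilpotent groups and Gowers norms}, Bull. Soc. Math. France \textbf{136} (2008), 405--437.

\bibitem{Jen} S.~A. Jennings, \emph{The structure of the group ring of a $p$-group over a modular field}, Trans. Amer. Math. Soc. \textbf{50} (1941), 175--185.

\bibitem{KM} M.~Kompatscher and P.~Mayr, \emph{Every finite nilpotent loop has a supernilpotent loop as reduct}, arXiv:2409.12484.

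\bibitem{Laz} M.~Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{71} (1954), 101--190.

\bibitem{Lei} A.~Leibman, \emph{Polynomial mappings of groups}, Israel J. Math. \textbf{129} (2002), 29--60.

\bibitem{Opr} J.~Opr\v{s}al, \emph{A relational description of higher commutators in Mal'cev varieties}, Algebra Universalis \textbf{76} (2016), 367--383.

\bibitem{Pa} I.~B.~S. Passi, \emph{Polynomial maps on groups}, J. Algebra \textbf{9} (1968), 121--151.

\bibitem{Plo} B.~I. Plotkin, \emph{Remarks on stable representations of nilpotent groups}, Trudy Moskov. Mat. Obshch. \textbf{29} (1973), 191--206.

\bibitem{Rips} E.~Rips, \emph{On the fourth integer dimension subgroup}, Israel J. Math. \textbf{12} (1972), 342--346.

\bibitem{SS} \v{Z}.~Semani\v{s}inov\'a and D.~Stanovsk\'y, \emph{Three concepts of nilpotence in loops}, Results Math. \textbf{78} (2023).

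\end{thebibliography}

\end{document}
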